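\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,algorithm,algorithmic,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\DeclareMathOperator{\polylog}{polylog}
\newcommand{\eps}{\epsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[1]{\langle#1\rangle}
\newcommand{\Explore}{\textup{\texttt{Explore}}}
\newcommand{\LocalCut}{\textup{\texttt{LocalCut}}}
\newcommand{\Flood}{\textup{\texttt{Flood}}}

\begin{document}
\title{Local Graph Clustering with Cheeger's Guarantee\\ in Nearly Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A local clustering algorithm receives one vertex of a set of conductance $\phi$ and volume $\gamma$, and looks for a sparse cut nearby. Oveis Gharan and Trevisan showed how to reach conductance $O(\sqrt{\phi/\eps})$, which matches Cheeger's inequality, with volume $O(\gamma^{1+\eps})$. Their algorithm spends $\gamma^{\eps}\phi^{-1/2}\polylog n$ time per unit of output volume. The known algorithms that avoid the factor $\gamma^\eps$ lose about $\sqrt{\log\gamma}$ in the conductance.

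We remove the factor $\gamma^\eps$. Our algorithm finds a set $S$ of conductance $O(\sqrt{\phi/\eps})$ and volume $\gamma^{1+\eps}\polylog\gamma$ in time $\mu(S)\,\phi^{-1/2}\polylog\gamma$, where $\mu(S)$ is the volume of $S$. So Cheeger's guarantee can be attained in time nearly linear in the size of the output. We also show that locality does not force the square root: a deterministic local algorithm reaches conductance $(1+\eps)\phi$ in time $\gamma^{O(1/\eps)}$, and this exponent is optimal up to a constant factor.

The main tool is a pair of branching random walks that prune each other. A particle is kept only if short walks sent ahead from it collide with those of the other population.
\end{abstract}

\section{Introduction}
Throughout, $G=(V,E)$ is a finite undirected graph on $n$ vertices, none of them isolated. For $S\subseteq V$ we write $\partial(S)$ for the number of edges with exactly one end in $S$. The \emph{volume} and \emph{conductance} of $S$ are
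$$\mu(S):=\sum_{v\in S}d(v),\qquad \phi(S):=\partial(S)/\mu(S).$$
If $G$ has a cut of conductance $\phi$, spectral partitioning finds one of conductance $O(\sqrt\phi)$, by Cheeger's inequality \cite{AM85,Alo86}. This bound does not deteriorate as the graph grows, but the algorithm reads all of $G$.

A \emph{local} algorithm starts from a typical vertex of an unknown set $U$ with $\phi(U)\le\phi$ and $\mu(U)\le\gamma$, and explores $G$ through its adjacency lists. Its efficiency is measured by the \emph{work/volume ratio}, the running time divided by the volume of the output. As is usual in this area, we call the time nearly linear when this ratio is polynomial in $\log n$ and $1/\phi$.

Spielman and Teng \cite{ST04} gave the first such algorithm. Andersen, Chung and Lang \cite{ACL06} obtained conductance $O(\sqrt{\phi\log n})$ with ratio $\phi^{-1}\polylog n$, and Andersen and Peres \cite{AP09} lowered the ratio to $\phi^{-1/2}\polylog n$. Oveis Gharan and Trevisan \cite{OT12} (see also \cite{KL12} and the journal version \cite{AOPT16}) eliminated the logarithm from the conductance. They obtain conductance $O(\sqrt{\phi/\eps})$ and volume $O(\gamma^{1+\eps})$, with expected ratio $O(\gamma^\eps\phi^{-1/2}\log^2n)$. For fixed $\eps$ this is not nearly linear, and making $\gamma^\eps$ polylogarithmic brings back a factor $\sqrt{\log\gamma/\log\log\gamma}$ in the conductance.

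Later work gave better guarantees under additional expansion assumptions \cite{KLL17,CKL17}, and faster computation of PageRank \cite{WY26,CWY26,Zho26}. Most recently, Li, Xu, Yang and Zhou \cite{LXYZ26} reached time $\gamma^{1+o(1)}$, independent of $\phi$, in a model with idealized linear system solves. Their conductance guarantee is still $O(\sqrt{\phi\log\gamma})$. To our knowledge, \cite{OT12,AOPT16} has remained the fastest local algorithm with Cheeger's guarantee. The question raised in \cite{OT12}, whether that guarantee is compatible with nearly linear time, was answered there only up to the factor $\gamma^\eps$. We answer it in full.

\begin{theorem}\label{thm:main}
Given a vertex $v$, a volume $\gamma\ge2$, and $\phi,\eps\in(0,1)$, the randomized algorithm $\LocalCut$ halts in time $\gamma^{1+\eps}\phi^{-1/2}\polylog\gamma$. It either reports failure or outputs a set $S$ such that
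\begin{enumerate}
\item $\phi(S)=O(\sqrt{\phi/\eps})$,
\item $\mu(S)\le\gamma^{1+\eps}\polylog\gamma$,
\item the time spent in this run is at most $\mu(S)\,\phi^{-1/2}\polylog\gamma$.
\end{enumerate}
Every $U$ with $\phi(U)\le\phi$ and $\mu(U)\le\gamma$ has a subset $U'$ of volume at least $\mu(U)/2$ such that, for $v\in U'$, the probability of failure is at most $1/\gamma$.
\end{theorem}

All hidden constants, including the exponents of the logarithms, are absolute. The exponents are large and we have not optimized them. The ratio in item 3 holds on every run that produces an output, and it does not involve $n$. When $\gamma^\eps$ exceeds a fixed power of $\log\gamma$, halving $\eps$ absorbs the logarithms in item 2. In the remaining range the factor $\gamma^\eps$ of \cite{OT12} is already polylogarithmic. One should not expect volume $O(\gamma)$ in item 2, since that would refute the small set expansion hypothesis \cite{RS10,KL12}.

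It is natural to ask next whether a local algorithm must lose a square root at all. Flow-based methods avoid this loss when they are given a seed \emph{set} that already covers much of $U$ \cite{AL08,OZ14,FWY20}, or when $U$ satisfies internal connectivity and smoothness conditions \cite{WFH17}. We show that a single seed suffices, with no further assumption, if we allow time polynomial in $\gamma$.

\begin{theorem}\label{thm:flow}
Given $v$, $\gamma\ge2$, and $\phi,\eps\in(0,1]$, the deterministic algorithm $\Flood$ runs in time $\gamma^{O(1/\eps)}$. Every $U$ with $\phi(U)\le\phi$ and $\mu(U)\le\gamma$ has a subset $U'$ of volume at least $\frac{\eps}{1+\eps}\mu(U)$ such that, for $v\in U'$, the output $S$ satisfies $\phi(S)\le(1+2\eps)\phi$ and $\mu(S)\le\gamma^{O(1/\eps)}$.
\end{theorem}

For $\eps=1$ this is a $3$-approximation from half of the seeds. Trying every seed gives a bicriteria approximation scheme for the expansion profile $\min_{\mu(S)\le\gamma}\phi(S)$. It complements the $\sqrt{\phi/\eps}$ bound of \cite{OT12,KL12} and the logarithmic approximation of \cite{BFK11}, both of which allow less slack in the volume. In Section~\ref{sec:lower} we prove that $\gamma^{\Omega(1/\eps)}$ queries are necessary.

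We fall short of the ideal statement in two ways. We do not remove the factor $\phi^{-1/2}$ from Theorem~\ref{thm:main}. We also do not know whether conductance $\phi\polylog\gamma$ can be reached in nearly linear time.

\subsection{Techniques}
To obtain Cheeger's guarantee one follows a random walk for about $\eps\log\gamma/\phi$ steps. By then all but a $\gamma^{-\Theta(\eps)}$ fraction of the walk may have left $U$, and the algorithms of \cite{OT12,KL12} pay for the part that has escaped. We discard that part as we go.

We use particles that walk, branch by a factor $b=\polylog\gamma$ in each generation, and merge when they meet. Inside $U$ the population cannot grow forever, so merges must eventually become common. We then look at the generation $T$ that maximizes a discounted $\ell_p$ norm of the particle density, with $p$ slightly above $1$. Maximality has two consequences. First, a level set $A$ of the density at time $T$ holds the walk for a whole generation, so there is a sparse cut of about the size of $A$. Second, $s$ generations before $T$, the number of useful particles is smaller than its final value by a factor of nearly $b^{s}$.

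The second fact leaves us time to test every particle. We run two independent populations, and each particle sends about $b^{s/2}$ \emph{scouts} $s$ generations ahead. By the birthday paradox, a particle with many descendants in $A$ has a scout that meets a scout of the other population. By H\"older's inequality, few particles pass this test. A generation lasts $\tau\approx1/\phi$ steps and spreads a particle over volume at least $\sqrt\tau$. So it is enough to track particles on a random $1/\sqrt\tau$ fraction of the graph, and this gives the factor $\phi^{-1/2}$.

Several ingredients have precedents. Collisions of random walks are a standard tool for testing expansion \cite{GR00,CPS15}. Pruning a population of walks recalls the method of Aldous and Vazirani \cite{AV94}. Watching walks on a random set of terminals is used in \cite{DGGP19}. Our count of merges is a bubble estimate of the kind used in percolation \cite{AN84}. Lemma~\ref{lem:stay} is a form of the escape bound of \cite{OT12}, and the last step is the flow improvement of \cite{LR04}.

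Theorem~\ref{thm:flow} uses an $\ell_1$ analogue of PageRank in which every downhill edge is saturated. It is related to capacity releasing diffusion \cite{WFH17}, and we modeled it on the weak inverse mean curvature flow of Huisken and Ilmanen \cite{HI01}. We show that, until a sparse subset of $U$ has been covered, the flow inside $U$ decays more slowly than the density does.

\section{Preliminaries}
\subsection{Notation}
Degree queries, neighbor queries, arithmetic, random sampling and dictionary operations take unit time. For disjoint $X,Y\subseteq V$, let $e(X,Y)$ be the number of edges between them.

We split each vertex $u$ into $d(u)$ \emph{sites}, and let $\Omega$ be the set of all sites. A set $S\subseteq V$ is identified with its $\mu(S)$ sites. Norms and inner products use the counting measure on $\Omega$, and $\one_S$ is an indicator vector. Inequalities between vectors or matrices are entrywise. For a matrix $L$, we write $L_Y$ for its restriction to $Y\times Y$ and $\norm L$ for its spectral norm. We use two standard facts: a nonnegative matrix whose row and column sums are at most $c$ has norm at most $c$, and a doubly stochastic matrix contracts every $\ell_p$ norm.

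Until the end of Section~\ref{sec:alg} we assume that $\gamma$ exceeds a large absolute constant, that $\eps\ge1/\ln\gamma$, and that $1/\gamma\le\phi\le\eps/20000$. The other cases are easy and are treated in the proof of Theorem~\ref{thm:main}. We set
$$b:=\ln^3\gamma,\qquad \xi:=\frac{\eps}{100},\qquad \tau:=\Big\lfloor\frac{\xi\ln b}{100\phi}\Big\rfloor,\qquad \rho:=\tau^{-1/2}.$$
Then $\xi\ln b/(200\phi)\le\tau\le b/\phi$ and $\rho\gamma\ge1$. Let $T^*=O(\ln\gamma)$ be the least integer with $b^{(1-\xi)T^*}\ge4\rho\gamma$. A component of $G$ is \emph{large} if its volume exceeds $b/\phi$.

\subsection{Random Walks}
Let $W$ be the following walk on sites: take one step of the lazy random walk on $G$, then choose a uniform site of the vertex reached. The matrix $W$ is symmetric and stochastic, with spectrum in $[0,1]$. If $g$ is constant on the sites of each vertex, then
\begin{equation}\label{eq:dir}
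\ip{g,(I-W)g}=\tfrac12\textstyle\sum_{\{u,w\}\in E}(g(u)-g(w))^2.
\end{equation}
The next bound is well known (see, e.g., \cite{LO18}).

\begin{lemma}\label{lem:heat}
In a large component, $W^j(x,y)\le4/\sqrt{\min(j,\tau)}$ for all $j\ge1$. Hence, from any start, the expected number of visits to a given site among $\tau$ consecutive positions is at most $9\sqrt\tau$.
\end{lemma}
\begin{proof}
Since $W^j$ is positive semidefinite, it is enough to bound $h_j:=W^j(x,x)$. We may assume $h_j>2/\tau$. Let $q=W^j\one_x$. The differences $h_i-h_{i+1}$ are nonnegative and nonincreasing, so $\ip{q,(I-W)q}=h_{2j}-h_{2j+1}\le h_j/j$. The set where $q\ge h_j/2$ has volume at most $2/h_j<\tau$. So some path of at most $2/h_j$ edges leads from $x$ out of this set. By \eqref{eq:dir} and Cauchy--Schwarz along the path, $\ip{q,(I-W)q}\ge h_j^3/16$. Thus $h_j\le4/\sqrt j$.
\end{proof}

One generation of our process uses the symmetric stochastic matrix
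$$P:=\frac1\tau\sum_{j=2\tau}^{3\tau-1}W^j.$$
In a large component, $P\le4\rho$. An \emph{$s$-probe} from a site $y$ takes $s-1$ steps of $P$ and then $2\tau$ steps of $W$, and lists the current site together with the next $\tau-1$ sites of the $W$-walk. It costs $O(s\tau)$ time, and it lists a site $z$ an expected $\tau P^s(y,z)$ times.

\subsection{A Branching Walk with Merging}
Consider a random network whose nodes are the pairs $(y,t)$ with $y\in\Omega$ and $t\ge0$. Each node is open with probability $\rho$. Each arc $(y,t)\to(z,t+1)$ is open with probability $1-e^{-bP(y,z)/\rho}$. All these choices are independent. A path is \emph{open} if its arcs are open and so are all its nodes after the first. Let $K_t(x,y)$ be the probability that an open path leads from $(x,0)$ to $(y,t)$.

We say that one node \emph{touches} a later node if they are joined by a path whose arcs and interior nodes are open. For $t\ge1$, the node $(x,0)$ touches $(y,t)$ with probability $K_t(x,y)/\rho$. Reversing time shows that $K_t$ is symmetric. With the union bound we get, for $s,t\ge1$,
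\begin{equation}\label{eq:K}
K_t\le\rho,\qquad K_{s+t}\le K_sK_t,\qquad K_t\le b^tP^t.
\end{equation}

\subsection{Minimum Cuts}
Peng \cite{Pen16} showed that a $(1+\eta)$-approximate minimum $s$-$t$ cut in an undirected graph with $m$ edges and polynomially bounded capacities can be found, with high probability, in time $m\,\eta^{-3}\polylog m$. We apply this as follows.

\begin{lemma}\label{lem:cut}
Let $Q\subseteq V$ and $\eta\in(0,1)$, and suppose $\mu(Q),\psi,1/\psi\le\gamma^{O(1)}$. In time $\mu(Q)\eta^{-3}b^{O(1)}$ we can find a set $S\subseteq Q$ that, with probability at least $1/2$, maximizes $\psi\mu(S)-\partial(S)$ over subsets of $Q$ up to an additive error $\eta\psi\mu(Q)$.
\end{lemma}
\begin{proof}
Contract $V\setminus Q$ to a sink, and join a source to each $w\in Q$ with capacity $\psi d(w)$. The cut defined by $S$ has value $\psi\mu(Q)-(\psi\mu(S)-\partial(S))$, and the minimum is at most $\psi\mu(Q)$.
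\end{proof}

\section{Collisions Inside Non-Expanding Sets}\label{sec:crowd}
In this section we show that the branching walk must collide with itself near any set of small conductance, and we use the collisions to define a target for the algorithm. Call a site $x$ of a large component \emph{crowded} if
$$\frac1\rho\sum_yK_t(x,y)^2\ \ge\ b^{(1-\xi)t-5}\qquad\text{for some }1\le t\le T^*.$$
This depends only on the vertex that contains $x$. Let $m:=\lceil16/(\xi\ln b)\rceil=O(\ln\gamma)$.

\begin{proposition}\label{prop:seed}
Let $\phi(U)\le\phi$ and $\mu(U)\le\gamma$. There is $U'\subseteq U$ of volume at least $\mu(U)/2$ such that, for every $v\in U'$ in a large component, a $P$-walk $X_0,\dots,X_m$ from a site of $v$ meets a crowded site with probability at least $1/b$.
\end{proposition}

The proof compares two estimates. The walk quickly leaves any small set without crowded sites, but it leaves $U$ slowly.

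\begin{lemma}\label{lem:bubble}
Let $Y$ be a set of at most $\gamma$ sites in large components, none of them crowded. Then $\norm{P_Y}\le b^{-\xi/2}$.
\end{lemma}
\begin{proof}
Let $L=(K_1)_Y$ and $\lambda=\norm L$, and let $h\ge0$ be a unit eigenvector of $L$ for $\lambda$. We first show that $\lambda<b^{1-\xi}$. Suppose not, and put $T=T^*$. We consider only paths whose sites lie in $Y$. Give a path from $(x,0)$ to $(y,T)$ the weight $h(x)h(y)$. The expected total weight of the open paths is $\ip{h,L^Th}=\lambda^T\ge4\rho\gamma$.

Call an open path \emph{solitary} if no other open path has the same ends. Each pair of ends has at most one solitary path, and its last node must be open. So the solitary paths have expected weight at most $\rho\norm h_1^2\le\rho\gamma$.

Any other open path contains a \emph{bubble}, that is, a subpath that is not solitary although all its proper subpaths are. Let $\pi$ be a bubble. Its length $s$ is at least $2$, and two things hold:
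\begin{enumerate}[(a)]
\item the path $\pi^-$ obtained by deleting the last step of $\pi$ is solitary;
\item a second open path joins the ends of $\pi$ and shares no arc or interior node with $\pi$.
\end{enumerate}
Indeed, a shared interior node would give a shorter subpath that is not solitary.

Fix a path $\pi$ from $(x,0)$ to $(y,s)$, and condition on its being open. As events in the remaining variables, (a) is decreasing and (b) is increasing, and (b) has probability at most $K_s(x,y)/\rho$. By Harris's inequality \cite{Har60} they are negatively correlated. For a given last site $z$ of $\pi^-$, the events that $\pi^-$ is open and solitary are disjoint, so their probabilities sum to at most $K_{s-1}(x,z)$. Hence the expected number $R_s(x,y)$ of bubbles from $(x,0)$ to $(y,s)$ satisfies
$$R_s(x,y)\le\frac1\rho K_s(x,y)\sum_{z\in Y}K_{s-1}(x,z)K_1(z,y).$$
Using Cauchy--Schwarz and $K_1\le bP$, the row sum at $x$ is at most
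$$\frac b\rho\norm{K_s\one_x}_2\norm{K_{s-1}\one_x}_2,$$
and the column sum at $y$ is at most
$$\frac1\rho\sum_{z\in Y}K_1(z,y)\norm{K_s\one_y}_2\norm{K_{s-1}\one_z}_2.$$
No site of $Y$ is crowded, so both are at most $b^{(1-\xi)s-4}\le b^{-4}\lambda^s$. Thus $\norm{R_s}\le b^{-4}\lambda^s$.

Different time layers are independent. So the open paths that contain a bubble have expected weight at most
$$\sum_{i,s}\ip{h,L^iR_sL^{T-i-s}h}\le T^2b^{-4}\lambda^T\le\lambda^T/2.$$
It follows that $\lambda^T\le2\rho\gamma$, a contradiction.

It remains to pass from $K_1$ to $P$. We have $K_1(x,y)=\rho(1-e^{-bP(x,y)/\rho})$. Since $P\le4\rho$, this is at least $P(x,y)/8$. Therefore
$$0\le bP(x,y)-K_1(x,y)\le\frac{b^2P(x,y)^2}{2\rho}\le\frac{b^3K_1(x,y)^2}{\rho}.$$
For $x\in Y$ the right side sums over $y$ to at most $1/b$. Hence $\norm{P_Y}\le b^{-\xi}+b^{-2}$. This is at most $b^{-\xi/2}$, because $b^{\xi/2}-1\ge\xi/2\ge1/b$.
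\end{proof}

\begin{lemma}[cf.\ \cite{OT12}]\label{lem:stay}
Let $\phi(U)\le\phi$, and let $B\subseteq U$ have $\mu(B)\ge\mu(U)/2$. The $W$-walk from a uniform site of $B$ stays in $U$ for $j$ steps with probability at least $\frac18(1-4\phi)^j$.
\end{lemma}
\begin{proof}
The spectrum of $W_U$ lies in $[0,1]$, and $\ip{\one_U,(I-W_U)\one_U}\le\phi\mu(U)/2$. Let $\Pi$ project onto the eigenspaces with eigenvalue at least $1-4\phi$. Then $\norm{(I-\Pi)\one_U}_2^2\le\mu(U)/8\le\mu(B)/4$, so $\ip{\Pi\one_B,\one_U}\ge\mu(B)/2$. This gives $\norm{\Pi\one_B}_2^2\ge\mu(B)/8$. The probability in question is at least $\ip{\one_B,W_U^j\one_B}/\mu(B)\ge\frac18(1-4\phi)^j$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:seed}]
Let $B$ be the set of vertices of $U$ in large components for which the conclusion fails, and suppose $\mu(B)\ge\mu(U)/2$. Let $Y$ be the set of sites of $U$ that lie in large components and are not crowded. Start the $P$-walk at a uniform site of $B$, and put $z=b^{-\xi m/4}$. Then $e^{-4}b^{-1/400}\le z\le e^{-4}$.

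The walk uses at most $3m\tau$ steps of $W$. By Lemma~\ref{lem:stay}, it stays in $U$ with probability at least $\frac18e^{-24\phi m\tau}\ge z/8$. By Lemma~\ref{lem:bubble}, it stays in $Y$ with probability at most $\sqrt{|Y|/\mu(B)}\,\norm{P_Y}^m\le\sqrt2z^2<z/16$. So it meets a crowded site with probability more than $z/16>1/b$. This contradicts the definition of $B$, and we take $U'=U\setminus B$.
\end{proof}

Next we choose the target. From now on $p:=21/20$.

\begin{proposition}\label{prop:target}
Let $x$ be crowded, and let $f_t:=K_t\one_x/\rho$. There are an integer $1\le T\le T^*$, a power of two $M\ge1$, and a nonempty set $A\subseteq\Omega$ such that, with $N:=\rho|A|$,
\begin{enumerate}[i)]
\item $Mf_T\ge1$ on $A$;
\item $M\le b^{6-0.99T}N$, and $\rho\norm{Mf_{T-s}}_p^p\le b^{1-0.99s}N$ for $0\le s<T$;
\item $\norm{W^\tau\one_{A'}}_2^2\ge b^{-O(1)}|A'|$ for every $A'\subseteq A$ with $|A'|\ge|A|/16$;
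\item $M$ and $|A|$ are at most $\gamma^{1+\eps}b^{O(1)}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $T$ maximize $\rho\norm{f_t}_p^p\,b^{-(1-\xi)t}$ over $1\le t\le T^*$, and write $f=f_T$. Since $f_t\le1$ and $x$ is crowded,
\begin{equation}\label{eq:score}
\rho\norm f_p^p\ge b^{(1-\xi)T-5}.
\end{equation}
Let $g=\frac1\tau\sum_{j=\tau}^{2\tau-1}W^jf_{T-1}$, where $f_0=\one_x/\rho$. By \eqref{eq:K}, $f\le bW^\tau g$. We claim that $\norm g_p^p\le b^5\norm f_p^p$. For $T\ge2$, the choice of $T$ gives $\norm g_p\le\norm{f_{T-1}}_p\le\norm f_p$. For $T=1$, Lemma~\ref{lem:heat} gives $g\le4$. Since $\rho\norm g_1=1$, we get $\rho\norm g_p^p\le4$, and the claim follows from \eqref{eq:score}.

Let $\theta_0=b^{-20(\xi T+6)}$. Since $\norm f_1\le b^T/\rho$, the sites with $f<\theta_0$ contribute at most $\theta_0^{1/20}b^T/\rho\le\norm f_p^p/b$ to $\norm f_p^p$. The other values of $f$ fall into $O(\ln\gamma)$ dyadic ranges. So there is $\theta=1/M\ge\theta_0/2$, with $M\ge1$ a power of two, such that $A_0=\{\theta\le f<2\theta\}$ satisfies $|A_0|\theta^p\ge2\norm f_p^p/b$. In particular, $\norm g_p^p\le b^6|A_0|\theta^p$.

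Let $B=\{g\ge\theta/4b\}$, so that $|B|\le b^8|A_0|$. Let $g^+$ be the restriction of $g$ to the sites where $g>b^{160}\theta$. Then
$$\norm{g^+}_1\le(b^{160}\theta)^{-1/20}\norm g_p^p\le b^{-2}|A_0|\theta.$$
So $bW^\tau g^+>\theta/4$ on at most $4|A_0|/b$ sites. Delete these sites from $A_0$ to obtain $A$, which has $|A|\ge|A_0|/2$. Item (i) is clear. On $A$ we have
$$\theta\le bW^\tau g\le\theta/4+\theta/4+b^{161}\theta\,W^\tau\one_B,$$
so $W^\tau\one_B\ge b^{-162}$ there. Item (iii) now follows from $\norm{W^\tau\one_{A'}}_2^2\ge\ip{\one_{A'},W^\tau\one_B}^2/|B|$.

By construction, $\rho\norm{Mf}_p^p\le bN$. The choice of $T$ and $\xi\le0.01$ then give the second part of (ii). The first part follows from \eqref{eq:score} and $M\le M^p$.

Finally, $M$ and $|A|$ are both at most $Mb^T/\rho\le b^{(1+20\xi)T+O(1)}/\rho$. We have $b^{(1-\xi)T}\le4b\rho\gamma$ and $(1+20\xi)/(1-\xi)\le1+\eps$. So this quantity is at most $b^{O(1)}(\rho\gamma)^{1+\eps}/\rho\le b^{O(1)}\gamma^{1+\eps}$, which proves (iv).
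\end{proof}

\section{Local Graph Clustering in Nearly Linear Time}\label{sec:alg}
In this section we prove Theorem~\ref{thm:main}. Fix sufficiently large absolute constants $C_1,C_2,C_3$, chosen in this order, and let $\psi:=C_1\sqrt{\phi/\eps}$. The main subroutine is Algorithm~\ref{alg:explore}.

\begin{algorithm}[htb]
\caption{$\Explore(x,T,M)$}\label{alg:explore}
\begin{algorithmic}[1]
\STATE Create $M$ red and $M$ blue families. Each has its own independent copy of the random network, and starts with one particle at $x$.
\FOR{$t=1,\dots,T-12$}
\STATE \emph{Advance.} In each family, replace the particles by one particle at each open node of layer $t$ that receives an open arc from a current particle.
\STATE \emph{Prune.} Let $s=T-t$ and $a_s=b^{5+0.55s}$. Draw a new set $H$ that contains each site independently with probability $\rho$. Each particle, at a site $y$, draws its \emph{scouts}: an independent Poisson process on $H$ of intensity $a_sP^s(y,\cdot)/\rho$. Keep a particle only if one of its scouts shares a site with a scout of the other color.
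\ENDFOR
\STATE Let $s=\min(T,12)$. Run $\lceil b^{C_1+1}\rceil$ independent $(s+1)$-probes from each red particle. Let $Q$ be the set of vertices $w$ whose sites are listed at least $b\sqrt\tau\,d(w)/2$ times in total.
\RETURN the set $S\subseteq Q$ given by Lemma~\ref{lem:cut} with $\eta=b^{-C_2}$.
\end{algorithmic}
\end{algorithm}

\begin{proposition}\label{prop:explore}
Let $x$ be crowded, and let $T,M,A$ be as in Proposition~\ref{prop:target}. With probability at least $1/20$, $\Explore(x,T,M)$ takes time $|A|\sqrt\tau\,b^{O(1)}$ and returns a set $S$ with $\phi(S)\le\psi$ and $|A|b^{-O(1)}\le\mu(S)\le|A|b^{O(1)}$.
\end{proposition}

We prove this through four lemmas, in which $x,T,M,A,N$ are as in Proposition~\ref{prop:target}. The first shows how to implement the loop. An advance step draws, from each particle at $y$, a Poisson process of intensity $bP(y,\cdot)/\rho$ on the open nodes of the next layer, and keeps its support. So both steps of the loop are instances of one task.

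\begin{lemma}\label{lem:sample}
Let $H$ contain each site independently with probability $\rho$, with membership decided on demand. Fix a site $y$ in a large component, an integer $s\ge1$, and $1\le a\le\gamma^{O(1)}$. In expected time $O(abs\tau)$ we can draw a Poisson process on $H$ of intensity $aP^s(y,\cdot)/\rho$, up to a coupling error whose average over $H$ is $\gamma^{-\omega(1)}$.
\end{lemma}
\begin{proof}
Let $Z=\lceil b\sqrt\tau\rceil$. Run a Poisson number of $s$-probes from $y$, with mean $aZ/\sqrt\tau$. For each probe choose $J$ uniformly from $\{1,\dots,Z\}$, and report the $J$-th entry of its list that lies in $H$, if there is one. Given $H$, the reported points form a Poisson process. Its intensity would be exactly $aP^s(y,\cdot)/\rho$ if no list had more than $Z$ entries in $H$. So if $D\le\tau$ is the number of such entries in one list, the missing intensity has expected total mass at most $a\sqrt\tau\,\Pr[D>Z]$. This bounds the coupling error.

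Let $k=\lceil\ln^{1.4}\gamma\rceil$ and $\ell=k\lceil18\sqrt\tau\rceil$. By Lemma~\ref{lem:heat}, Markov's inequality and the Markov property, a site that has just been listed is listed $\ell$ more times with probability at most $2^{-k}$. So, except with probability $\tau2^{-k}$, no site is listed more than $\ell$ times. Given such a list, $D/\ell$ is a sum of independent variables in $[0,1]$, and its mean is at most $1$. By the Chernoff bound it exceeds $k$ with probability at most $2^{-k}$. As $k\ell\le Z$, we get $\Pr[D>Z]\le(\tau+1)2^{-k}=\gamma^{-\omega(1)}$.
\end{proof}

In the next two lemmas the Poisson processes are exact. We write $\bn_1,\bn_2$ for the vectors that count the red and the blue particles at each site.

\begin{lemma}\label{lem:few}
Just before the pruning step with parameter $s$, the expected number of particles of each color is at most $b^{9-0.9s}N$. At the end of the loop it is at most $b^6N$.
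\end{lemma}
\begin{proof}
Consider the pruning step at time $t=T-s$, and write $a=a_s$. Given the current particles, a red particle at $y$ is kept with probability at most
$$\min\Big\{1,\ \sum_z\rho\cdot\frac{aP^s(y,z)}\rho\cdot\frac{a(P^s\bn_2)(z)}\rho\Big\}\le\big(a^2(P^{2s}\bn_2)(y)/\rho\big)^{1/20}.$$
Let $\bar\bn_1,\bar\bn_2$ be the counts that the same networks would produce with no pruning at all. Then $\bn_j\le\bar\bn_j$. Moreover $\bar\bn_1$ and $\bar\bn_2$ are independent, and each has mean $\rho F$, where $F=Mf_t$. By Jensen's and H\"older's inequalities, the expected number of red particles kept is at most
$$\rho\sum_yF(y)\big(a^2(P^{2s}F)(y)\big)^{1/20}\le a^{1/10}\rho\norm F_p\norm{P^{2s}F}_p^{1/20}\le a^{1/10}\rho\norm F_p^p.$$
By Proposition~\ref{prop:target}(ii), this is at most $b^{0.5+0.055s}\cdot b^{1-0.99s}N\le b^{1.5-0.9s}N$. The same holds for blue.

An advance step multiplies the expected count by at most $b$. This proves the first claim for every pruning step except the first, which is covered by $M\le b^{6-0.99T}N$. The same two bounds give the second claim, according to whether or not the loop is executed.
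\end{proof}

The next lemma says that pruning does little damage to the coverage of $A$.

\begin{lemma}\label{lem:cover}
Let $s=\min(T,12)$. With probability at least $1/7$, at the end of the loop there is $A'\subseteq A$ with $|A'|\ge|A|/16$ and $P^s\bn_1\ge\rho\,b^{-13}\one_{A'}$.
\end{lemma}
\begin{proof}
At any moment, let $c_j(z)$ be the conditional probability, given the past, that some current particle of color $j$ touches $(z,T)$ in the network of its family. With $s$ layers remaining, \eqref{eq:K} gives
\begin{equation}\label{eq:c}
c_j\le K_s\bn_j/\rho\le b^sP^s\bn_j/\rho.
\end{equation}
Define the potential
$$\Phi:=\rho\sum_{z\in A}c_1(z)c_2(z)\ \le\ N.$$
Initially $c_j(z)=1-(1-f_T(z))^M\ge1-1/e$ on $A$, so $\Phi\ge N/3$. An advance step preserves the expectation of each $c_j(z)$, and the two colors advance independently. So it preserves $\E\Phi$.

Now consider a pruning step with parameter $s\ge12$. Put $\kappa=a_sb^{-s}$, so that $\kappa^2=b^{10-0.9s}\le1$. Define the \emph{importance} of a red particle at $y$ to be $I=\sum_zK_s(y,z)c_2(z)$, and symmetrically for blue. We have
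$$c_1c_2-c_1'c_2'\le(c_1-c_1')c_2+c_1(c_2-c_2')\qquad\text{whenever }0\le c_j'\le c_j.$$
By the union bound, $\Phi$ therefore drops by at most the total importance of the deleted particles.

At a site $z\in H$, the scouts of the red particle have intensity at least $\kappa K_s(y,z)/\rho$. By \eqref{eq:c}, the blue scouts have total intensity at least $\kappa c_2(z)$. Both lower bounds lie in $[0,1]$, where $1-e^{-u}\ge u/2$. Different sites are independent. So the particle is deleted with probability at most
$$\prod_z\Big(1-\rho\cdot\frac{\kappa K_s(y,z)}{2\rho}\cdot\frac{\kappa c_2(z)}2\Big)\le e^{-\kappa^2I/4}.$$
Its expected contribution to the loss is at most $Ie^{-\kappa^2I/4}\le2/\kappa^2$. By Lemma~\ref{lem:few}, the step lowers $\E\Phi$ by at most $4b^{9-0.9s}N/\kappa^2=4N/b$.

At the end, $\E\Phi\ge N/3-4TN/b\ge N/4$. So $\Phi\ge N/8$ with probability at least $1/7$. In that event $A'=\{z\in A:c_1(z)\ge1/16\}$ has at least $|A|/16$ elements, and \eqref{eq:c} finishes the proof.
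\end{proof}

\begin{lemma}\label{lem:round}
Suppose the conclusion of Lemma~\ref{lem:cover} holds. Then, with probability $1-o(1)$, the set $Q$ contains a set $S^*$ with $\psi\mu(S^*)-\partial(S^*)\ge\psi|A|b^{-O(1)}$.
\end{lemma}
\begin{proof}
Let $g=P\one_{A'}$. It takes values in $[0,1]$ and is constant on the sites of each vertex. Apply Jensen's inequality to the spectral measure of $\one_{A'}$. By Proposition~\ref{prop:target}(iii),
$$\norm g_2^2\ge\norm{W^{3\tau}\one_{A'}}_2^2\ge|A'|\big(\norm{W^\tau\one_{A'}}_2^2/|A'|\big)^3\ge b^{-C}|A'|$$
for an absolute constant $C\ge1$ that does not depend on $C_1$. Let $\Lambda=C\ln b/\tau=O(\phi/\eps)$. An eigenvalue $1-\lambda$ of $W$ corresponds to an eigenvalue at most $e^{-2\lambda\tau}$ of $P$, and $\lambda e^{-4\lambda\tau}$ is decreasing for $\lambda\ge\Lambda$. Hence
$$\ip{g,(I-W)g}\le\Lambda\norm g_2^2+\Lambda e^{-4\Lambda\tau}|A'|\le2\Lambda\norm g_2^2.$$

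We now round $g$ in the usual way. Let $h=\max(g-b^{-C}/4,0)$. Since $\norm g_1=|A'|$, we have $\norm h_2^2\ge\norm g_2^2/2$. By \eqref{eq:dir}, $\sum_{\{u,w\}\in E}(h(u)-h(w))^2\le8\Lambda\norm h_2^2$. Cauchy--Schwarz then gives
$$\sum_{\{u,w\}\in E}|h(u)^2-h(w)^2|\le4\sqrt\Lambda\,\norm h_2^2\le\frac\psi2\norm h_2^2.$$
So the sets $S_r=\{h^2>r\}$ satisfy $\int_0^1(\psi\mu(S_r)-\partial(S_r))\,dr\ge\frac\psi2\norm h_2^2$, and one of them can serve as $S^*$. It has volume at most $4b^C|A|$. On its sites, $P^{s+1}\bn_1\ge\rho b^{-13}g\ge\rho b^{-C_1}$.

Fix $w\in S^*$. Let $X_i$ count the sites of $w$ in the list of the $i$-th probe, and let $X=\sum_iX_i$. Then
$$\E X\ge b^{C_1+1}\cdot\tau\cdot\rho b^{-C_1}d(w)=b\sqrt\tau\,d(w).$$
By Lemma~\ref{lem:heat} and the Markov property, $\E X_i^2\le18\sqrt\tau\,d(w)\,\E X_i$. The lower tail bound for sums of independent nonnegative variables gives
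$$\Pr[X\le\E X/2]\le\exp\Big(-\frac{(\E X)^2}{8\sum_i\E X_i^2}\Big)\le e^{-b/144}.$$
A union bound over the $\gamma^{O(1)}$ vertices of $S^*$ shows that $S^*\subseteq Q$ with probability $1-o(1)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:explore}]
By Lemmas~\ref{lem:sample} and~\ref{lem:few}, the pruning step with parameter $s$ has expected cost
$$O(b^{9-0.9s}N\cdot a_sbs\tau)\le N\tau b^{O(1)}.$$
The advance steps and the final probes obey the same bound, and $N\tau=|A|\sqrt\tau$. The expected number of calls to Lemma~\ref{lem:sample} is $\gamma^{O(1)}$. In each call, $H$ is independent of the starting site. So the total coupling error is $o(1)$.

By Markov's inequality and Lemmas~\ref{lem:cover} and~\ref{lem:round}, with probability at least $1/10$ three things hold together. The time so far is $|A|\sqrt\tau\,b^{O(1)}$, there are at most $100b^6N$ red particles, and $Q$ contains $S^*$. The final probes then list $N\tau b^{O(1)}$ sites in all. By the definition of $Q$, we get $\mu(Q)\le N\sqrt\tau\,b^{O(1)}=|A|b^{O(1)}$.

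If $C_2$ is large enough, then with probability at least $1/2$ Lemma~\ref{lem:cut} returns, in time $|A|b^{O(1)}$, a set $S\subseteq Q$ with $\psi\mu(S)-\partial(S)\ge\psi|A|b^{-O(1)}$. Such a set has $\phi(S)\le\psi$ and $\mu(S)\ge|A|b^{-O(1)}$.
\end{proof}

The full algorithm guesses the parameters, trying small volumes first.

\begin{algorithm}[htb]
\caption{$\LocalCut(v,\gamma,\phi,\eps)$}\label{alg:main}
\begin{algorithmic}[1]
\STATE Search from $v$ up to volume $b/\phi$. If this exhausts the component of $v$, return the component.
\FOR{each power of two $\Gamma\in[b^{-6}\sqrt\tau,\ \gamma^{1+\eps}b^{C_3}]$, in increasing order}
\FOR{each $1\le T\le T^*$ and each power of two $1\le M\le\gamma^2b^{C_3}$, repeated $\lceil b^4\rceil$ times}
\STATE Choose $i\in\{0,\dots,m\}$ uniformly, take $i$ steps of $P$ from a site of $v$ to reach $x$, and run $\Explore(x,T,M)$. Abandon this trial after time $\Gamma\sqrt\tau\,b^{C_3}$.
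\STATE If the trial gives $S$ with $\phi(S)\le\psi$ and $\Gamma b^{-C_3}\le\mu(S)\le\Gamma b^{C_3}$, return $S$.
\ENDFOR
\ENDFOR
\STATE Report failure.
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first justify the standing assumptions. Raising $\gamma$ to a large constant, and then $\eps$ to $1/\ln\gamma$, weakens the bounds by constant factors only. If $\phi<1/\gamma$, then $\partial(U)=0$. In this case we search from $v$ up to volume $\gamma$ and return its component if it is exhausted. If $\phi>\eps/20000$, we return $\{v\}$ provided $d(v)\le\gamma$. In all other cases we run Algorithm~\ref{alg:main}.

A component returned in line 1 satisfies all three items. For a set returned in line 5, items 1 and 2 are checked by the algorithm. The time spent up to the end of round $\Gamma$ is $O(b/\phi)+\Gamma\sqrt\tau\,b^{O(1)}$. Since $\Gamma\ge b^{-6}\sqrt\tau$ and $1/(b\phi)\le\tau\le b/\phi$, this is at most $\Gamma\phi^{-1/2}b^{O(1)}$. Item 3 and the overall time bound follow.

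Finally, let $U'$ be given by Proposition~\ref{prop:seed}, and let $v\in U'$ lie in a large component. In each trial, $x$ is crowded with probability at least $1/(b(m+1))$. To a crowded $x$ associate the values $T,M$ of Proposition~\ref{prop:target} and the power of two $\Gamma\in[|A|,2|A|)$. Item (ii) of that proposition gives $|A|\ge b^{-6}\sqrt\tau$. Together with item (iv), this shows that the algorithm tries this triple.

There are $O(\ln^3\gamma)=O(b)$ triples. So, by Proposition~\ref{prop:explore}, there is one for which each trial succeeds with probability at least $b^{-3}$. All of its trials fail with probability at most $e^{-b}\le1/\gamma$.
\end{proof}

\section{Approximating the Expansion Profile Within a Constant}\label{sec:flow}
In this section we prove Theorem~\ref{thm:flow}; the earlier parameters are no longer used. Let
$$\psi=(1+\eps)\phi,\qquad K=1+\lceil8/\eps\rceil,\qquad\theta_0=(3\gamma)^{-2(K+1)}.$$
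As before, we may assume $\phi\ge1/\gamma$. We may also assume $\psi\le1$, since otherwise $\{v\}$ is a valid output.

The algorithm grows a set $Q$ and maintains an amount $f(w)$ of flow waiting at each $w\notin Q$. For $X\subseteq V\setminus Q$, let $f(X)=\sum_{w\in X}f(w)$ and
$$c(X):=e\big(X,V\setminus(Q\cup X)\big)+\psi\mu(X).$$

\begin{algorithm}[htb]
\caption{$\Flood(v,\gamma,\phi,\eps)$}
\begin{algorithmic}[1]
\STATE Let $Q=\emptyset$, $f(v)=1$, and $f=0$ elsewhere.
\WHILE{some nonempty $X\subseteq V\setminus Q$ has $f(X)/c(X)>\theta_0$}
\STATE Choose $X$ with the largest such ratio $\theta$. Add $X$ to $Q$, and send $\theta$ units of flow along every edge from $X$ to $V\setminus Q$.
\ENDWHILE
\RETURN a nonempty subset of $Q$ of minimum conductance.
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:flood}
The successive ratios $\theta$ are nonincreasing, $\mu(Q)\le1/(\psi\theta_0)$, and $\Flood$ can be implemented in time $\gamma^{O(1/\eps)}$.
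\end{lemma}
\begin{proof}
A step lowers the total waiting flow by exactly $\theta\psi\mu(X)$. This gives the bound on $\mu(Q)$. Suppose $X$, of ratio $\theta$, is followed by $X'$, of ratio $\theta'$, and let primes denote values after the first of these steps. Then
$$f(X\cup X')-\theta c(X\cup X')=f'(X')-\theta c'(X')=(\theta'-\theta)c'(X').$$
The left side is at most $0$ by the choice of $X$. So $\theta'\le\theta$.

To implement a step, we first minimize the submodular function $F_{\theta_0}$, where $F_\theta(X)=c(X)-f(X)/\theta$. This is a minimum cut problem in $G-Q$, with unit edges, source arcs of capacity $f(w)/\theta_0$, and sink arcs of capacity $\psi d(w)$. Use shortest augmenting paths. The search scans the neighbors of a vertex only if its sink arc is saturated, and saturated sink arcs stay saturated. So it scans total volume at most $1/(\psi\theta_0)$, and it finds a minimizer $X_0$ among the scanned vertices in time $\gamma^{O(1/\eps)}$.

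Suppose $X$ has the largest ratio $\theta>\theta_0$. By submodularity, $F_{\theta_0}(X\cap X_0)\le F_{\theta_0}(X)<0$, so $X\cap X_0\ne\emptyset$. Since $f(X\cap X_0)\le f(X)$, we also have $F_\theta(X\cap X_0)\le F_\theta(X)=0$. Thus the largest ratio is attained inside $X_0$. There it can be found in polynomial time by parametric minimum cuts \cite{GGT89}, and so can the final output. We may round $\psi$ for the purposes of exact arithmetic, or take the inputs to be rational. Each step then adds polynomially many bits to the common denominator of $f$, and there are at most $\mu(Q)$ steps.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
Let $U'$ maximize $\psi\mu(\cdot)-\partial(\cdot)$ over the subsets of $U$. Then $\psi\mu(U')\ge(\psi-\phi)\mu(U)$, which is the claimed volume bound. Comparing $U'$ with $U'\setminus Z$ shows that
\begin{equation}\label{eq:core}
e(Z,V\setminus U')\le e(Z,U'\setminus Z)+\psi\mu(Z)\qquad\text{for all }Z\subseteq U'.
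\end{equation}
Let $v\in U'$, and let $\theta_1\ge\dots\ge\theta_k>\theta_0$ be the ratios chosen by the algorithm. We have $k\ge1$, because $\{v\}$ initially has ratio at least $1/(2\gamma)$. The first set chosen contains $v$, and $\theta_1\le1/\psi\le\gamma$. After step $i$, put
$$Z_i=Q\cap U',\qquad J_i=f(U'\setminus Q),\qquad L_i=e(Z_i,V\setminus U')+\psi\mu(Z_i).$$
We claim that
\begin{equation}\label{eq:stop}
L_i>K\,e(Z_i,U'\setminus Z_i)\qquad\text{for some }i\ge1.
\end{equation}
The theorem follows from this claim. Indeed, by \eqref{eq:core}, the nonempty set $Z=Z_i\subseteq Q$ then has $(K-1)e(Z,U'\setminus Z)<2\psi\mu(Z)$. Using \eqref{eq:core} once more,
$$\partial(Z)\le2e(Z,U'\setminus Z)+\psi\mu(Z)\le(1+\eps/2)\psi\mu(Z)\le(1+2\eps)\phi\,\mu(Z).$$

Suppose that \eqref{eq:stop} fails, and let $\Phi_i(\theta)=J_i+\theta L_i$. Consider step $i$. Let $Y=Z_i\setminus Z_{i-1}$, and let $r=e(Y,U'\setminus Z_i)$. Just before the step, the maximality of $\theta_i$ gives
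$$f(Y)\le\theta_ic(Y)\le\theta_i(r+L_i-L_{i-1}).$$
Also $J_i\ge J_{i-1}-f(Y)+\theta_ir$. Hence $\Phi_i(\theta_i)\ge\Phi_{i-1}(\theta_i)$. In particular $\Phi_1(\theta_1)\ge1$, since $J_0=1$ and $L_0=0$.

Every edge from $Z_i$ to $U'\setminus Z_i$ has delivered at least $\theta_i$ units of flow. As \eqref{eq:stop} fails, this gives $\theta L_i\le KJ_i$ for all $\theta\le\theta_i$. Equivalently, with $\beta=K/(K+1)$, the function $\Phi_i(\theta)\theta^{-\beta}$ is nonincreasing on $(0,\theta_i]$. Chaining these inequalities, we obtain
$$\Phi_k(\theta_0)\theta_0^{-\beta}\ge\Phi_1(\theta_1)\theta_1^{-\beta}\ge1/\gamma.$$
On the other hand, the stopping rule gives $J_k\le\theta_0c(U'\setminus Q)\le2\theta_0\gamma$, and $L_k\le2\gamma$. So
$$\Phi_k(\theta_0)\theta_0^{-\beta}\le4\gamma\,\theta_0^{1/(K+1)}=\frac4{9\gamma}.$$
This contradiction proves \eqref{eq:stop}.
\end{proof}

\section{A Lower Bound for Local Approximation Schemes}\label{sec:lower}
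In this section we show that the exponent in Theorem~\ref{thm:flow} has the right order. We consider algorithms that query and output only vertices they have already seen.

\begin{proposition}
There is $c>0$ such that, for every $0<\eps\le1/6$ and infinitely many $\gamma$, some graph has a set $U$ of volume $\gamma$ with the following property. Choose the vertex names and the orders of the adjacency lists at random. Then, from any seed in $U$, an algorithm that makes at most $q=\gamma^{c/\eps}$ queries finds a set of conductance at most $(1+2\eps)\phi(U)$ with probability at most $1/10$.
\end{proposition}
\begin{proof}
Take a cubic graph with $k$ vertices and girth $g=\Omega(\log k)$ \cite{ES63}. Replace each edge by a path of length $\ell=\lfloor1/(3\eps)\rfloor\ge2$, and let $U$ be the resulting vertex set. Join each subdivision vertex to the root of its own complete binary tree, of depth greater than $q$. Every vertex that the algorithm can reach then has degree $3$. We have $|U|\le3k\ell/2$ and $\partial(U)=|U|-k$, so $\phi(U)\le(1-2\eps)/3$. A set of vertices of degree $3$ that induces a forest has conductance greater than $1/3$. So a successful output contains a cycle, and the algorithm must see a vertex of $U$ at distance $D=\lfloor\ell g/2\rfloor-1$ from the seed.

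Until this happens, its view is that of an infinite cubic tree. We may generate the view first, and then map the tree into the graph by matching the children of each node to the available neighbors at random. A path of length $D$ in $U$ has at least $D/2-1$ subdivision vertices in its interior, and at each of them the image continues in $U$ with probability $1/2$. So a given node at depth $D$ is mapped into $U$ with probability at most $2^{1-D/2}$. The success probability is therefore at most $q2^{1-D/2}$. For large $k$ we have $2^{D/2}=k^{\Omega(\ell)}=\gamma^{\Omega(1/\eps)}$, which proves the proposition.
\end{proof}

\begin{thebibliography}{AOPT16}\small
\bibitem[ACL06]{ACL06} R.~Andersen, F.~Chung, K.~Lang. Local graph partitioning using PageRank vectors. FOCS 2006.
\bibitem[AL08]{AL08} R.~Andersen, K.~Lang. An algorithm for improving graph partitions. SODA 2008.
\bibitem[Alo86]{Alo86} N.~Alon. Eigenvalues and expanders. \emph{Combinatorica}, 1986.
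\bibitem[AM85]{AM85} N.~Alon, V.~Milman. $\lambda_1$, isoperimetric inequalities for graphs, and superconcentrators. \emph{J.~Combin.\ Theory B}, 1985.
\bibitem[AN84]{AN84} M.~Aizenman, C.~Newman. Tree graph inequalities and critical behavior in percolation models. \emph{J.~Stat.\ Phys.}, 1984.
\bibitem[AOPT16]{AOPT16} R.~Andersen, S.~Oveis Gharan, Y.~Peres, L.~Trevisan. Almost optimal local graph clustering using evolving sets. \emph{J.~ACM}, 2016.
\bibitem[AP09]{AP09} R.~Andersen, Y.~Peres. Finding sparse cuts locally using evolving sets. STOC 2009.
\bibitem[AV94]{AV94} D.~Aldous, U.~Vazirani. ``Go with the winners'' algorithms. FOCS 1994.
\bibitem[BFK+11]{BFK11} N.~Bansal, U.~Feige, R.~Krauthgamer, K.~Makarychev, V.~Nagarajan, J.~Naor, R.~Schwartz. Min-max graph partitioning and small set expansion. FOCS 2011.
\bibitem[CKL17]{CKL17} S.~O.~Chan, T.~C.~Kwok, L.~C.~Lau. Random walks and evolving sets: faster convergences and limitations. SODA 2017.
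\bibitem[CPS15]{CPS15} A.~Czumaj, P.~Peng, C.~Sohler. Testing cluster structure of graphs. STOC 2015.
\bibitem[CWY26]{CWY26} G.~Cui, Z.~Wei, M.~Yang. Revisiting local push: faster algorithms and optimal query complexity for PageRank and effective resistance. arXiv:2609.12076.
\bibitem[DGGP19]{DGGP19} D.~Durfee, Y.~Gao, G.~Goranci, R.~Peng. Fully dynamic spectral vertex sparsifiers and applications. STOC 2019.
\bibitem[ES63]{ES63} P.~Erd\H{o}s, H.~Sachs. Regul\"are Graphen gegebener Taillenweite mit minimaler Knotenzahl. \emph{Wiss.\ Z.\ Univ.\ Halle}, 1963.
\bibitem[FWY20]{FWY20} K.~Fountoulakis, D.~Wang, S.~Yang. $p$-Norm flow diffusion for local graph clustering. ICML 2020.
\bibitem[GGT89]{GGT89} G.~Gallo, M.~Grigoriadis, R.~Tarjan. A fast parametric maximum flow algorithm and applications. \emph{SIAM J.~Comput.}, 1989.
\bibitem[GR00]{GR00} O.~Goldreich, D.~Ron. On testing expansion in bounded-degree graphs. ECCC, 2000.
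\bibitem[Har60]{Har60} T.~Harris. A lower bound for the critical probability in a certain percolation process. \emph{Proc.\ Cambridge Philos.\ Soc.}, 1960.
\bibitem[HI01]{HI01} G.~Huisken, T.~Ilmanen. The inverse mean curvature flow and the Riemannian Penrose inequality. \emph{J.~Differential Geom.}, 2001.
\bibitem[KL12]{KL12} T.~C.~Kwok, L.~C.~Lau. Finding small sparse cuts locally by random walk. arXiv:1204.4666.
\bibitem[KLL17]{KLL17} T.~C.~Kwok, L.~C.~Lau, Y.~T.~Lee. Improved Cheeger's inequality and analysis of local graph partitioning using vertex expansion and expansion profile. \emph{SIAM J.~Comput.}, 2017.
\bibitem[LO18]{LO18} R.~Lyons, S.~Oveis Gharan. Sharp bounds on random walk eigenvalues via spectral embedding. \emph{IMRN}, 2018.
\bibitem[LR04]{LR04} K.~Lang, S.~Rao. A flow-based method for improving the expansion or conductance of graph cuts. IPCO 2004.
\bibitem[LXYZ26]{LXYZ26} R.-H.~Li, Q.~Xu, Y.~Yang, J.~Zhou. Nearly optimal Personalized PageRank computation. arXiv:2610.06959.
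\bibitem[OT12]{OT12} S.~Oveis Gharan, L.~Trevisan. Approximating the expansion profile and almost optimal local graph clustering. FOCS 2012; arXiv:1204.2021.
\bibitem[OZ14]{OZ14} L.~Orecchia, Z.~A.~Zhu. Flow-based algorithms for local graph clustering. SODA 2014.
\bibitem[Pen16]{Pen16} R.~Peng. Approximate undirected maximum flows in $O(m\polylog(n))$ time. SODA 2016; arXiv:1411.7631.
\bibitem[RS10]{RS10} P.~Raghavendra, D.~Steurer. Graph expansion and the unique games conjecture. STOC 2010.
\bibitem[ST04]{ST04} D.~Spielman, S.-H.~Teng. Nearly-linear time algorithms for graph partitioning, graph sparsification, and solving linear systems. STOC 2004.
\bibitem[WFH+17]{WFH17} D.~Wang, K.~Fountoulakis, M.~Henzinger, M.~Mahoney, S.~Rao. Capacity releasing diffusion for speed and locality. ICML 2017.
\bibitem[WY26]{WY26} Z.~Wei, M.~Yang. A simple active-set method for PageRank-based local graph clustering. arXiv:2608.16339.
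\bibitem[Zho26]{Zho26} B.~Zhou. Accelerated local algorithms for personalized and regularized PageRank. arXiv:2609.14918.
\end{thebibliography}
\end{document}
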